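\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mfo}{\mathfrak{o}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfe}{\mathfrak{e}}
\newcommand{\Mfo}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\clb}{\overline{\mathrm{Cl}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\pa}{\operatorname{par}}
\begin{document}

\title[Counting ideal classes of orders]{Counting the ideal classes of all orders of large degree}
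\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the ideal classes, invertible or not, of all orders of degree $n$ whose discriminant is at most $X$ in absolute value. Each class is counted at its multiplicator ring and weighted by the regulator. For $n\geq10^6$ the total is asymptotic to a constant times $X^{(\lfloor n^2/4\rfloor+1)/(2n-2)}$, with an extra factor $\log X$ when $n$ is odd. This is the analogue in large degree of the Gauss--Siegel mean value theorem. It also gives the total volume of the periodic torus orbits of bounded discriminant on the space of lattices. We prove a similar formula for the number of genera.

For every $n\geq2$, the ideal class monoid of an order $R$ has $O(|\disc R|^{\lfloor n^2/4\rfloor/(2n-2)+\varepsilon})$ elements, and this exponent is best possible. The main new ingredient is a bound for the dimension of a family of lattices whose multiplicator ring is allowed to move.
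\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We prove an asymptotic formula for the regulator-weighted number of ideal classes of all orders of a given large degree, ordered by discriminant; see Theorem \ref{intro:main}. In every degree, we also find the maximal order of growth of the ideal class monoid.

The model is the quadratic case. Gauss predicted in Articles 302 and 304 of the \emph{Disquisitiones} the mean value of the class numbers of quadratic orders, weighted by the regulator in the real case. The sum over discriminants up to $X$ grows like a constant times $X^{3/2}$; the proof was completed by Siegel \cite{Sie}. A quadratic order is Bass, so every ideal is invertible over its multiplicator ring. For Bass orders of any degree, Cho, Hong and Lee \cite{CHL} give closed formulas for the local orbital integrals and the number of genera, and they treat cubic orders in \cite{CHLcubic}. We put no condition on the order. In large degree the answer turns out to be governed by non-invertible ideals, and the exponent is about $n/8$.

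The argument falls into three parts. We first bound the dimension of a family of lattices in $\kappa((t))^n$ in terms of the multiplicator ring of its general member (Theorem \ref{thm:dim}). Next, $p$-adic integration turns this into a count of lattices in every \'etale $\Q_p$-algebra, uniformly in the ramification (Proposition \ref{prop:localzeta}). Lastly, we multiply the local counts and sum over number fields (Theorem \ref{thm:main}).

\subsection{Background on ideal class monoids and torus orbits}
\subsubsection{Ideal class monoids}
We use the notation of \cite{CHL}. Let $R$ be an order in a number field $E$ of degree $n\geq2$. Write $\clb(R)$ for the monoid of fractional $R$-ideals modulo $E^\times$, and $\Cl(R)$ for its group of units. Then
\[
\clb(R)=\bigsqcup_{R\subset R'\subset\Mfo_E}\cl(R'),\qquad \cl(R')=\{[I]\mid (I:I)=R'\}.
\]
Every homothety class of lattices in $E$ lies in exactly one set $\cl(R)$. Put
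\[
M(R)=\#\cl(R)\cdot\frac{\Reg(R)}{w(R)},\qquad g(R)=\#\bigl(\Cl(R)\backslash\cl(R)\bigr),
\]
where $w(R)$ is the number of roots of unity in $R$. We call $M(R)$ the \emph{mass} and $g(R)$ the \emph{number of genera}. The order $R$ is Gorenstein exactly when $g(R)=1$.

\subsubsection{Periodic torus orbits}
Compact orbits of the diagonal group on $\mathrm{PGL}_n(\Z)\backslash\mathrm{PGL}_n(\mathbb R)$ correspond to homothety classes of lattices in totally real fields of degree $n$, together with an ordering of the real embeddings. Up to normalization, the volume and the discriminant of an orbit are the regulator and the discriminant of the multiplicator ring. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite[Section 2]{ELMV} show that the number of orbits of discriminant at most $X$ lies between two powers of $X$.

\subsection{Main results}
Throughout the paper,
\[
Q=Q_n=\lfloor n^2/4\rfloor,\qquad a=\frac{Q+1}{n-1},\qquad
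b=\begin{cases}1&\text{if $n$ is even},\\2&\text{if $n$ is odd}.\end{cases}
\]

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $n\geq10^6$, and let $\mathcal F$ be any non-empty set of pairwise non-isomorphic number fields of degree $n$. Let $R$ run over all orders in the fields of $\mathcal F$. There are constants $C_{\mathcal F},C'_{\mathcal F}>0$ such that, as $X\to\infty$,
\begin{align*}
\sum_{|\disc R|\leq X}M(R)&\sim C_{\mathcal F}\,X^{a/2}(\log X)^{b-1},\\
\sum_{|\disc R|\leq X}g(R)&\sim C'_{\mathcal F}\,X^{(a-1)/2}(\log X)^{b-1}.
\end{align*}
\end{theorem}

Theorem \ref{thm:main} adds a power-saving error term and a formula for $C_{\mathcal F}$. One may take $\mathcal F$ to be all fields of degree $n$, or a single field. So every field carries a positive proportion of the total mass.

Apply the theorem to the totally real fields, sorted by their number of automorphisms. It shows that the periodic torus orbits of discriminant at most $X$ have total volume asymptotic to a constant times $X^{a/2}(\log X)^{b-1}$. The next theorem gives the exponent for their number.

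\begin{theorem}[Theorem \ref{thm:unweighted}]\label{intro:unweighted}
Let $n\geq10^6$, and let $R$ run over all orders of degree $n$, or over the totally real ones. Then
\[
\sum_{|\disc R|\leq X}\#\cl(R)=X^{a/2+o(1)}.
\]
\end{theorem}

The lower bound here uses the theorem on smooth shifted primes of the recent preprint \cite{OAI}. No other result of this paper depends on that preprint.

\begin{theorem}[Theorem \ref{thm:max} and Proposition \ref{prop:alln}]\label{intro:alln}
Let $n\geq2$ and $\varepsilon>0$.
\begin{enumerate}
\item Every order $R$ of degree $n$ satisfies $\#\clb(R)\ll_{n,\varepsilon}|\disc R|^{Q/(2n-2)+\varepsilon}$. The exponent $Q/(2n-2)$ cannot be lowered.
\item For every number field $E$ of degree $n$ and all $T\geq1$,
\[
T^{a}\ll_E\sum_{[\Mfo_E:R]\leq T}M(R)\ll_{E,\varepsilon}T^{n/4+2+\varepsilon}.
\]
\end{enumerate}
\end{theorem}

\subsubsection{Local--global argument}
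For an \'etale $\Q_p$-algebra $E$ of degree $n$, put
\begin{equation}\label{eq:Z}
Z_E(s)=\sum_{I\Mfo_E=\Mfo_E}[\Mfo_E:(I:I)]^{-s},
\end{equation}
where $I$ runs over lattices in $E$. The lattices in this sum that are stable under a given order are counted by the orbital integral of that order, in the sense of \cite{Yun,CHL}. The generating series of the masses in a number field is a constant times the Euler product of the series \eqref{eq:Z}.

If $E$ is unramified, about $b\,p^Q$ lattices in \eqref{eq:Z} have multiplicator ring $\Z_p+p\Mfo_E$. They come from the middle Grassmannians of $\Mfo_E/p\Mfo_E$, and they produce a pole of order $b$ at $s=a$. The difficulty is to show that all other orders together contribute less.

\subsubsection{Local theory: removing coordinates}
Let $\kappa$ be algebraically closed, and let $I$ be the general member of an irreducible family of lattices in $\kappa((t))^n$. Let $t^{k_1},\dots,t^{k_{n-1}}$ be the elementary divisors of $\kappa[[t]]^n/(I:I)$, and put $\delta=\sum_jk_j$. Theorem \ref{thm:dim} says that, for $n\geq10^6$, the family has dimension at most
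\begin{equation}\label{eq:introdim}
\frac{Q+1/2}{n-1}\,\delta-\frac n{25}\,\min_{y\in\mathbb R}\sum_j|k_j-y|.
\end{equation}
We never count the orders themselves. Instead we remove one coordinate at a time, either by projecting $I$ or by intersecting it with a coordinate hyperplane. A tangent space calculation bounds the number of parameters lost. When that bound is weak, we truncate the lattice, which makes its conductor larger.

\subsubsection{Ramification}
To sum over fields we need a large saving at each ramified prime. The second term of \eqref{eq:introdim} provides it. After a ramified base change, inertia forces the integers $k_j$ into different residue classes, so that they cannot all be close to one number.

\begin{remark}[Comparison with earlier work]
Cho, Hong and Lee \cite{CHLbound} bound $\#\clb(R)$ by means of the class number of $E$ and local orbital integrals. Our proof of Theorem \ref{intro:alln}(1) starts from the same reduction. Counting orders without their ideal classes is a different problem; see \cite{KMT}.

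The passage from a resolution of singularities to an Euler product is the method of Denef \cite{Den} and du Sautoy--Grunewald \cite{dSG}; see also \cite{CLT}. That method expresses an exponent through the numerical data of a resolution, but it does not compute them. The description of torus orbits by rational points of the variety of tori is taken from \cite{ELMV}. Our induction resembles Mirzakhani's proof \cite{Mir} of Schur's theorem on commuting matrices, in which $\lfloor n^2/4\rfloor$ also arises. For the sum over fields we use the bound of Lemke Oliver and Thorne \cite{LT}.
\end{remark}

\begin{remark}
The number $10^6$ has not been optimized. Some restriction on $n$ is needed in Theorem \ref{intro:main}, as the quadratic case shows. For $n<10^6$ we do not determine the exponent. For a fixed field, Theorem \ref{intro:alln}(2) confines it to an interval of length less than $7/4$.
\end{remark}

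\textbf{Organization.} Sections \ref{sec:lattices} and \ref{sec:dim} prove the dimension bound. Section \ref{sec:padic} counts lattices over $\Q_p$. Section \ref{sec:mean} proves the mean value theorems, and Section \ref{sec:unweighted} treats the counts without regulators.

\part{Local Theory}

\section*{Notations}
\begin{itemize}
\item $F$ is a complete discretely valued field with ring of integers $\mfo$. The letter $E$ denotes an \'etale $F$-algebra of degree $n$, with maximal order $\Mfo=\Mfo_E$.
\item A lattice is a finitely generated $\mfo$-submodule that spans $E$. We write $\ell$ for length over $\mfo$, and $(I:I')=\{u\in E\mid uI'\subset I\}$.
\item For a lattice $I$, put $R_I=(I:I)$, $\hat I=I\Mfo$ and $\check I=(I:\Mfo)$. Thus $\hat I$ is the smallest $\Mfo$-module containing $I$, and $\check I$ is the largest one contained in $I$.
\item $\delta(I)=\ell(\Mfo/R_I)$, and $v(E)$ is the valuation of the discriminant of $E/F$.
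\item $y^+=\max(y,0)$. Implied constants may depend on $n$, but not on the local field.
\item In Sections \ref{sec:lattices} and \ref{sec:dim}, $\mfo=\kappa[[t]]$ with $\kappa$ algebraically closed, $E=F^n$ and $\Mfo=\mfo^n$. There we allow $n=1$.
\end{itemize}

\section{Lattices in a split algebra}\label{sec:lattices}
This section estimates how many parameters a family of lattices loses when a coordinate is removed; see Proposition \ref{prop:fibre}.

\subsection{Invariants of a lattice}
Let $I$ be a lattice, let $R=R_I$, and let $\mff=(R:\Mfo)=\prod_it^{f_i}\mfo$ be the conductor. An element $u$ lies in $\mff$ exactly when $u\hat I\subset\check I$. Hence $\check I=\mff\hat I$.

\begin{definition}
Since $1\in R$, we can write $\Mfo/R\cong\bigoplus_{j=1}^{n-1}\mfo/t^{k_j}$ with $0\leq k_1\leq\dots\leq k_{n-1}$. Thus $\delta=\delta(I)=\sum_jk_j$. Put
\begin{gather*}
\alpha=\ell(\hat I/I),\qquad\beta=\ell(I/\check I),\qquad f=\sum_if_i=\alpha+\beta,\qquad k=\max_if_i,\\
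d=\ell\bigl(R/(\mfo+\mff)\bigr)=f-k-\delta,\qquad
\Delta=\min_{y\in\mathbb R}\sum_j|k_j-y|,\\
\delta_i=\sum_{j\leq n-1-i}k_j\quad(i\geq0),\qquad \bar f=\frac fn,\qquad\bar\delta=\frac{\delta}{n-1}\quad(n\geq2).
\end{gather*}
For another lattice $I'$ we write $\alpha(I')$, $f(I')$, and so on.
\end{definition}

The annihilator of $\Mfo/R$ is $t^k\mfo$, so $k=k_{n-1}$ when $n\geq2$. In particular $k\geq\bar f$ and $k\geq\bar\delta$.

Let $I^\vee$ be the dual of $I$ for the form $\sum u_iu'_i$. Then $R_{I^\vee}=R$ and $I^\vee\Mfo=\check I^{\,\vee}$. So duality exchanges $\alpha$ and $\beta$ and preserves the other invariants.

As $\kappa$ is infinite, $I$ contains a generator $u$ of the $\Mfo$-module $\hat I$. From $Ru\subset I$ we get $\alpha\leq\delta$, and dually $\beta\leq\delta$. Therefore
\begin{equation}\label{eq:f2delta}
f\leq2\delta.
\end{equation}

\subsection{The two minors of a lattice}
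Let $n\geq2$, and number the coordinates so that $f_n=k$. Put $E'=F^{n-1}$ and $\Mfo'=\mfo^{n-1}$.

\begin{definition}\label{def:minors}
The \emph{upper minor} $A$ of $I$ is its projection to $E'$. The \emph{lower minor} is $B=\{u\in E'\mid(u,0)\in I\}$. Put
\[
J=(B:A),\qquad C=(B:R_A),\qquad x=\ell(B/C),\qquad\lambda=\ell(\hat A/\hat C).
\]
\end{definition}
Here $C$ is the largest $R_A$-submodule of $B$. Thus $\check B\subset C\subset B\subset A$.

\begin{lemma}\label{lem:minors}
\begin{enumerate}
\item We have $A/B\cong\mfo/t^k$. The lattices $\hat A$ and $\check B$ are the projections of $\hat I$ and $\check I$. Moreover,
\[
\ell(A/\check B)=\beta,\qquad\alpha(A)=\alpha-k,\qquad\beta(B)=\beta-k.
\]
\item We have $\ell(\Mfo'/J)=\delta$. Each minor $I'\in\{A,B\}$ satisfies $f(I')\leq f-k$ and $k_j(I')\leq k_j$ for $j\leq n-2$. Consequently
\[
\delta_i(I')\leq\delta_{i+1},\qquad\bar f(I')\leq\bar f,\qquad\bar\delta(I')\leq\bar\delta\quad(n\geq3).
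\]
\item We have $\delta(A)=\delta-k-x$ and $\lambda\leq f-k-f(B)+(n-1)x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $i$-th component $\hat I_i$ of $\hat I$ is the $i$-th projection of $I$. The component $\check I_i$ is the intersection of $I$ with the $i$-th axis. This identifies $\hat A$ and $\check B$, and gives $\ell(\hat A/\check B)=f-k$. By Goursat's lemma, $A/B\cong\hat I_n/\check I_n\cong\mfo/t^k$. Projection induces an isomorphism $I/\check I\to A/\check B$. The three equalities follow.

(2) An element $(u,0)$ lies in $R$ exactly when $uA\subset B$. Hence $R=\mfo\cdot1\oplus(J\times0)$ and $\Mfo/R\cong\Mfo'/J$. By (1), the class of $1$ in $\Mfo'/J$ has the largest possible order $t^k$, so it generates a direct summand. Thus $\Mfo'/(\mfo+J)$ has invariants $k_1,\dots,k_{n-2}$.

Both $R_A$ and $R_B$ contain $\mfo+J$, which gives $k_j(I')\leq k_j$. Both minors lie between $\check B$ and $\hat A$, which gives $f(I')\leq f-k$. For the last two inequalities use $k\geq\bar f$ and $k\geq\bar\delta$.

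(3) The pairing $R_A\times A\to A/B\hookrightarrow F/\mfo$ has left kernel $J$ and right kernel $C$. Hence
\[
\delta-\delta(A)=\ell(R_A/J)=\ell(A/C)=k+x.
\]
Finally, $\ell(\hat A/\hat B)=f-k-f(B)$, and $t^xB\subset C$ gives $\ell(\hat B/\hat C)\leq(n-1)x$.
\end{proof}

\subsection{Families of lattices}
A \emph{family} is an irreducible locally closed subvariety $Y$, of finite dimension, of the affine Grassmannian of lattices in $E$. We refer to a family by its general member $I$, and we write $\pa(I)=\dim Y$ for its number of parameters.

We may always replace $Y$ by a dense open subset. So we assume that the numerical invariants in use, and the $\Mfo$-modules such as $\hat I$, $\check I$ and $\hat C$, are constant on $Y$. Passing to the dual, to a minor, or to the sum or intersection with a fixed lattice is then a morphism. Its image contains a dense open subset of its closure, and so defines another family.

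\begin{proposition}\label{prop:fibre}
Let $n\geq2$.
\begin{enumerate}
\item $\pa(I)\leq\pa(A)+\beta-(d-\lambda)^+$.
\item $\pa(I)\leq\pa(B)+\alpha$.
\item Let $I'$ be the sum or the intersection of $I$ with a fixed lattice. If the quotient between $I$ and $I'$ has length at most $z$, then $\pa(I)\leq\pa(I')+nz$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (2) follows from (1) applied to $I^\vee$, whose upper minor is $B^\vee$. For (3), the lattices of colength $z$ in a given lattice form a variety of dimension at most $(n-1)z$, and so do the overlattices.

For (1), we bound the dimension of the fibre of $Y$ over a fixed $A$. Consider the $R_A$-module
\[
V=\operatorname{Hom}_\mfo(A/\check B,\,F/\check I_n),\qquad\dim_\kappa V=\beta.
\]
Each $I$ in the fibre has the form $\{(u,y)\mid u\in A,\ y\bmod\check I_n=\phi(u)\}$ for a unique $\phi\in V$, and $B=\ker\phi$. These $\phi$ form a locally closed subset $V_0\subset V$. It suffices to prove that $\dim V_0\leq\beta-d+\lambda$.

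For $\phi\in V_0$, the map $r\mapsto r\phi$ from $R_A$ to $V$ has kernel $J$. Its rank is therefore $\delta-\delta(A)$, which is constant on $V_0$. The map depends linearly on $\phi$. A tangent vector to the variety of linear maps of a given rank sends the kernel into the image. So every tangent vector $\psi\in V$ to $V_0$ at $\phi$ satisfies
\[
J\psi\subset R_A\phi.
\]
All elements of $R_A\phi$ vanish on $C$. Hence $\psi$ vanishes on $JC$.

Choose $u\in C$ generating $\hat C$. Then $\ell(\hat A/Ju)=\lambda+\delta$ by Lemma \ref{lem:minors}(2). The tangent space thus has dimension at most
\[
\ell(A/Ju)=\lambda+\delta-(\alpha-k)=\beta-d+\lambda.\qedhere
\]
\end{proof}

\section{The dimension of a family of lattices}\label{sec:dim}
We now state the main theorem of Part 1.

\begin{theorem}\label{thm:dim}
Every family of lattices in $F^n$ satisfies the following inequalities.
\begin{enumerate}
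\item $\pa(I)\leq\frac n4\delta+\frac12f\leq\left(\frac n4+1\right)\delta$.
\item $\pa(I)\leq Q\bar f\leq Qk$.
\item If $n\geq10^6$, then $\pa(I)\leq\left(Q+\frac12\right)\bar\delta-\frac n{25}\Delta$.
\end{enumerate}
\end{theorem}

\subsection{Removing one coordinate}
\begin{proof}[Proof of Theorem \ref{thm:dim}(1)]
The second inequality is \eqref{eq:f2delta}. We prove the first by induction, the case $n=1$ being trivial. Put $\mu_A=f-k-f(A)$ and $\mu_B=f-k-f(B)$; both are non-negative. By Lemma \ref{lem:minors}(3),
\[
(d-\lambda)^+\geq\tfrac14(d-\lambda)\geq\tfrac14\bigl(d-\mu_B-(n-1)x\bigr).
\]
Insert this and the induction hypothesis for $A$ into Proposition \ref{prop:fibre}(1). The terms in $x$ cancel, and we get
\[
\pa(I)\leq\frac{n-1}4(\delta-k)+\frac{f-k}2-\frac d4+\beta-\frac{\mu_A}2+\frac{\mu_B}4.
\]
The same inequality for $I^\vee$ has $\alpha$ in place of $\beta$, with $\mu_A$ and $\mu_B$ exchanged. Averaging the two gives
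\[
\pa(I)\leq\frac{n-1}4(\delta-k)+\frac{f-k}2-\frac d4+\frac f2
=\frac n4\delta+\frac f2-\frac{nk-f}4.
\]
Since $f\leq nk$, this proves the claim.
\end{proof}

\subsection{Removing two coordinates}
There are two ways to remove two coordinates. The first is efficient when $\lambda$ is small, and the second when $\lambda$ is large.

\begin{lemma}\label{lem:double}
Let $n\geq3$. There are families $I_1,I_2$ in $F^{n-2}$ such that
\begin{align*}
\pa(I)&\leq\pa(I_1)+f-k-(d-\lambda)^+,&\bar f(I_1)&\leq\bar f,&\bar\delta(I_1)&\leq\bar\delta-x/n,\\
\pa(I)&\leq\pa(I_2)+f-k+nx,&\bar f(I_2)&\leq\bar f-\lambda/n,&\bar\delta(I_2)&\leq\bar\delta.
\end{align*}
Moreover $\delta_i(I_1),\delta_i(I_2)\leq\delta_{i+2}$ for all $i\geq0$. The assertions on $\bar\delta$ are omitted if $n=3$.
\end{lemma}

\begin{proof}
Let $I_1$ be a lower minor of $A$. The first bound follows from Proposition \ref{prop:fibre}(1) and (2), since $\beta+\alpha(A)=f-k$. The invariants of $I_1$ are bounded by Lemma \ref{lem:minors}, where we use $\bar\delta(A)=(\delta-k-x)/(n-2)\leq\bar\delta-x/n$.

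Put $B'=B\cap\hat C$, and let $I_2$ be an upper minor of $B'$. We have $\check B\subset C\subset B'\subset B$ and $B'\Mfo'=\hat C$. Therefore
\[
\ell(B/B')\leq x,\qquad\beta(B')\leq\beta-k,\qquad f(B')=f-k-\lambda.
\]
Apply Proposition \ref{prop:fibre} to the three steps $I\mapsto B\mapsto B'\mapsto I_2$. They lose at most $\alpha$, $nx$ and $\beta-k$ parameters, which proves the second bound. Since $R_{B'}\supset R_B$, we have $k_j(B')\leq k_j(B)$. Lemma \ref{lem:minors}(2) now bounds the invariants of $I_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}(2)]
The case $n=1$ is trivial. For $n=2$, Proposition \ref{prop:fibre} gives $\pa(I)\leq\min(\alpha,\beta)\leq\bar f$. For $n\geq3$, use $I_1$ and induction, noting that $f-k\leq(n-1)\bar f$ and $Q_n=Q_{n-2}+n-1$.
\end{proof}

The next lemma replaces a part of the cost $f-k$ by the smaller quantity $\delta$.

\begin{lemma}\label{lem:step}
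Let $\nu\geq4$. Suppose that all families in $F^{\nu-2}$ satisfy
\[
\pa(I)\leq U\bar\delta+G\bar f+\sum_iw_i\delta_i,
\]
where $U,w_i\geq0$ and $G\geq99\nu$. Put $\theta=\min\bigl(0.99,\ UG/(2\nu^3)\bigr)$. Then all families in $F^\nu$ satisfy
\[
\pa(I)\leq U\bar\delta+G\bar f+\sum_iw_i\delta_{i+2}+\theta\delta+(1-\theta)(\nu-1)\bar f.
\]
\end{lemma}

\begin{proof}
Put $S=U\bar\delta+G\bar f+\sum_iw_i\delta_{i+2}+f-k$. Lemma \ref{lem:double} gives
\[
\pa(I)\leq S-(d-\lambda)^+-Ux/\nu,\qquad\pa(I)\leq S+\nu x-G\lambda/\nu.
\]
Take the convex combination in which the second inequality has weight $\theta\nu/G\leq0.01$. The first then has weight at least $0.99\geq\max(\theta,1/2)$. Hence
\[
\pa(I)\leq S-\theta(d-\lambda)-\frac{Ux}{2\nu}+\frac{\theta\nu^2x}G-\theta\lambda\leq S-\theta d.
\]
It remains to note that $f-k-\theta d=\theta\delta+(1-\theta)(f-k)$ and $f-k\leq(\nu-1)\bar f$.
\end{proof}

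\subsection{The induction in large degree}
\begin{proposition}\label{prop:almost}
Let $n\geq10^6$. There is $\gamma\in[0,0.026]$ such that all families in $F^n$ satisfy
\[
\pa(I)\leq\left(Q+\tfrac12\right)\bar\delta+\gamma Q(\bar f-\bar\delta)-0.11\,n\Delta.
\]
\end{proposition}

\begin{proof}
We use only ranks $\nu\equiv n\pmod2$. Let $\nu_0$ be the least such rank with $\nu_0\geq n/10$, and let $\nu_1$ be the greatest with $\nu_1\leq n/8$. By Theorem \ref{thm:dim}(2), the bound $\pa(I)\leq U\bar\delta+G\bar f$ holds in rank $\nu_0$ with
\[
U=\tfrac12,\qquad G=Q_{\nu_0}\geq n^2/401\geq99n.
\]
We apply Lemma \ref{lem:step} repeatedly. Neither $U$ nor $G$ will decrease.

\emph{Ranks $\nu_0<\nu\leq\nu_1$.} Write $\theta\delta=\theta(\nu-1)\bar\delta$. Each step then adds $\theta(\nu-1)$ to $U$ and $(1-\theta)(\nu-1)$ to $G$. So $U+G=Q_\nu+\frac12$ in rank $\nu$. Since $n/10\leq\nu-1$ and $\nu\leq n/8$, the increase of $U$ is at least
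\[
\min\Bigl(0.099\,n,\ U\cdot\frac{n^2(\nu-1)}{802\,\nu^3}\Bigr)\geq\min(0.099\,n,\ U/13).
\]
Thus $U$ reaches $802n$ within $8103+14\log(1604n)$ steps. At least $n/80-2$ steps are available, which is enough for $n\geq10^6$.

\emph{Ranks $\nu_1<\nu\leq n$.} Now $UG\geq2n^3$, so $\theta=0.99$. We keep $U$ fixed, and treat $\theta\delta=\theta\delta_0$ as a new term of the sum $\sum w_i\delta_i$. In rank $n$ we arrive at
\begin{equation}\label{eq:endrun}
\pa(I)\leq U\bar\delta+G\bar f+0.99\sum_{i\in\mathcal I}\delta_i,\qquad\mathcal I=\{0,2,\dots,n-\nu_1-2\}.
\end{equation}
Here
\[
U+G+0.99\sum_{i\in\mathcal I}(n-1-i)=Q+\tfrac12,\qquad G\leq Q_{\nu_1}+0.01\,Q\leq0.026\,Q.
\]

Put $n'=n-1$ and $r_l=\#\{j\mid k_j\geq l\}$ for $l\geq1$. Then $\delta_i=\sum_l(r_l-i)^+$. The minimum defining $\Delta$ is attained at a median of the $k_j$, so $\Delta=\sum_l\min(r_l,n'-r_l)$. It follows that
\[
(n'-i)\bar\delta-\delta_i=\sum_l\frac{\min\bigl(r_l(n'-i),\ i(n'-r_l)\bigr)}{n'}\geq\frac{\min(i,n'-i)}{n'}\,\Delta.
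\]
The sum of $\min(i,n'-i)/n'$ over $i\in\mathcal I$ differs by less than $10$ from
\[
\frac n2\int_0^{7/8}\min(u,1-u)\,du=\frac{31}{256}\,n.
\]
So it exceeds $0.12\,n$. Substituting in \eqref{eq:endrun} proves the proposition with $\gamma=G/Q$.
\end{proof}

\subsection{Elimination of the conductor}
\begin{proof}[Proof of Theorem \ref{thm:dim}(3)]
Let the integer $y$ be a median of the $k_j$. Put
\[
z=\sum_j(k_j-y)^+,\qquad z'=\sum_j(y-k_j)^+,\qquad\text{so that }\Delta=z+z'.
\]
Since $y\leq\bar\delta+z'/(n-1)$, we have $Qy\leq Q\bar\delta+nz'/2$. Define
\[
\mfa=\mff+t^y\Mfo,\qquad\mfe=\mff\mfa^{-1}\subset\Mfo,\qquad\rho=\ell(\Mfo/\mfe).
\]
Then $f=\ell(\Mfo/\mfa)+\rho\leq ny+\rho$. So Proposition \ref{prop:almost} gives
\begin{equation}\label{eq:first}
\pa(I)\leq\left(Q+\tfrac12\right)\bar\delta+\gamma\left(Q\rho/n+nz'/2\right)-0.11\,n\Delta.
\end{equation}

We look for a second bound in which $\rho$ has the opposite sign. Note that $\ell((R+\mfa)/R)=z$. Multiplication by a generator $u\in I$ of $\hat I$ maps $(R+\mfa)/R$ onto $(I+\mfa\hat I)/I$. Applying this to $I$ and to $I^\vee$, we get
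\begin{equation}\label{eq:tails}
\ell\bigl((I+\mfa\hat I)/I\bigr)\leq z,\qquad\ell\bigl(I/(I\cap\mfe\hat I)\bigr)\leq z.
\end{equation}
Put $I^\sharp=I+\mfa\hat I$ and $I'=I^\sharp\cap(\mfa+\mfe)\hat I$. The module $I^\sharp/I'$ is a quotient of $I/(I\cap\mfe\hat I)$. Hence $\pa(I)\leq\pa(I')+2nz$ by Proposition \ref{prop:fibre}(3).

By \eqref{eq:tails}, the image of $I^\sharp$ in $\hat I/\mfe\hat I$ has length at most $2z$. Thus $\ell((\mfa+\mfe)/\mfe)\leq2z$. Since $\mfa\hat I\subset I'\subset(\mfa+\mfe)\hat I$, we find
\[
f(I')\leq\ell\bigl((\mfa+\mfe)/\mfa\bigr)=\ell(\Mfo/\mfa)-\rho+\ell\bigl((\mfa+\mfe)/\mfe\bigr)\leq ny-\rho+2z.
\]
Theorem \ref{thm:dim}(2) for $I'$ now yields
\begin{equation}\label{eq:second}
\pa(I)\leq Q\bar\delta-Q\rho/n+nz'/2+5nz/2.
\end{equation}

Add $\gamma$ times \eqref{eq:second} to \eqref{eq:first}. The terms in $\rho$ cancel, and
\[
\pa(I)\leq\left(Q+\tfrac12\right)\bar\delta-\frac{0.11-2.5\gamma}{1+\gamma}\,n\Delta.
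\]
The last fraction is at least $0.045/1.026>1/25$.
\end{proof}

\section{Counting lattices over a \texorpdfstring{$p$}{p}-adic field}\label{sec:padic}
This section deduces from Theorem \ref{thm:dim} the estimates for $Z_E(s)$ that Part 2 requires. From now on $n\geq2$.

\subsection{The variety of \'etale subalgebras}
Let $\mathcal X$ be the variety over $\Q$ of $n$-dimensional \'etale subalgebras of the matrix algebra $\mathrm M_n$. It is the quotient of $\GL_n$ by the normalizer of the diagonal torus $\mathrm T$. The \'etale $S_n$-cover $\mathcal Z=\GL_n/\mathrm T\to\mathcal X$ records an ordering of the primitive idempotents.

Let $\omega$ be the quotient of the standard invariant top forms of $\GL_n$ and $\mathrm T$. It is a form on $\mathcal Z$ that is $S_n$-invariant up to sign. So $\omega^{\otimes2}$ descends to $\mathcal X$, and we get a measure $|\omega|$ on $\mathcal X(F)$ for each local field $F$.

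A point $\xi\in\mathcal X(F)$ is an algebra $E_\xi\subset\mathrm M_n(F)$. The module $F^n$ is free of rank one over it. So $\mfo^n$ defines a homothety class of lattices in $E_\xi$, with multiplicator ring $R_\xi=E_\xi\cap\mathrm M_n(\mfo)$.

\begin{lemma}\label{lem:measure}
Let $F$ have residue field $\F_q$. Let $\varphi\geq0$ be a function of lattices in $E$ that is invariant under $E^\times\rtimes\operatorname{Aut}(E)$. Then
\[
\int_{\{\xi\,\mid\,E_\xi\cong E\}}\varphi\,|\omega|\ \asymp\ q^{v(E)/2}\sum_{\hat I=\Mfo_E}\varphi(I).
\]
\end{lemma}

\begin{proof}
The domain of integration is $\GL_n(F)/(E^\times\rtimes\operatorname{Aut}E)$. The standard form of $\mathrm T$ induces a measure on $E^\times$. It gives $\Mfo_E^\times$ the volume $q^{-v(E)/2}\prod_j(1-q_j^{-1})$, where the $q_j$ are the orders of the residue fields of $\Mfo_E$. Unfolding shows that the integral equals
\[
\frac{\operatorname{vol}\GL_n(\mfo)}{\#\operatorname{Aut}(E)\cdot\operatorname{vol}\Mfo_E^\times}\sum_{\hat I=\Mfo_E}\varphi(I).\qedhere
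\]
\end{proof}

Take the closure of $\mathcal X$ in the Grassmannian of $n$-planes in $\mathrm M_n$. Let $\mathcal R$ be the tautological bundle of algebras on it, and let $\mathfrak d$ be the discriminant of the matrix trace form on $\mathcal R$. The algebras on the boundary are not reduced, so $\mathfrak d$ vanishes exactly on the boundary. The fibre of $\mathcal R$ at the $\mfo$-point extending $\xi$ is $R_\xi$. Hence $\mathfrak d(\xi)$ has valuation $2\delta+v(E_\xi)$.

By Hironaka's theorem, the closure has a projective resolution $\widetilde{\mathcal X}$ over $\Q$ that is an isomorphism over $\mathcal X$ and whose boundary has strict normal crossings. Let $D_i$ be the finitely many geometric components of the boundary. We attach to each of them the following data.
\begin{itemize}
\item $L_i\geq1$ is the order of vanishing of $\mathfrak d$ along $D_i$.
\item $2(P_i+1)$ is the order of the pole of $\omega^{\otimes2}$ along $D_i$.
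\item $\sigma_i\in S_n$ generates an inertia group of $\mathcal Z\to\mathcal X$ at $D_i$. Its order is $e_i$, and $v_i$ is $n$ minus its number of cycles.
\end{itemize}

\subsection{Boundary divisors and families of lattices}
Fix $i$ and write $e=e_i$, $\sigma=\sigma_i$. Let $D'$ be a divisor above $D_i$, with inertia group $\langle\sigma\rangle$, in the normalization of $\widetilde{\mathcal X}_{\overline\Q}$ in $\mathcal Z$. Let $\mfo'$ be the local ring of $D'$, with uniformizer $\pi$.

Taking eigenvalues embeds $R'=\mathcal R\otimes\mfo'$ as a subring of $(\mfo')^n$. Let $1,\pi^{k_1},\dots,\pi^{k_{n-1}}$ be its elementary divisors. We call $(k_j)$ the \emph{type} of $D_i$, and we write $\Delta_i$ for the corresponding value of $\Delta$. Comparing discriminants gives $\sum_jk_j=eL_i/2$.

\begin{lemma}\label{lem:divisor}
\begin{enumerate}
\item For some algebraically closed $\kappa$, there is a family of lattices in $\kappa((t))^n$ with invariants $(k_j)$ and with $\pa(I)\geq eP_i$.
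\item If $n\geq11$, then $\Delta_i\geq ev_i/7$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a small smooth affine neighbourhood $W$ of the generic point of $D'$. We may assume that the boundary of $W$ is the smooth divisor $\pi=0$, and that the eigenvalue map has the above Smith normal form on all of $W$. The form $\omega$ has a pole of order $eP_i+1$ along $\pi=0$.

Spread these data out and reduce them modulo a large prime. By the Lang--Weil estimate, the $\F_q[[t]]$-points of $W$ at which $\pi$ has valuation one have volume $\gg q^{eP_i}$, as $\F_q$ runs over the large extensions of the residue field. Each of these points defines a lattice in the split algebra with invariants $(k_j)$.

The lattices with these invariants and with $\hat I=\Mfo$ lie between $t^{k_{n-1}}\Mfo$ and $\Mfo$, and form a constructible set. By Lemma \ref{lem:measure}, this set has $\gg q^{eP_i}$ points over $\F_q$. So its dimension is at least $eP_i$.

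(2) We may choose $\sigma$ so that $\sigma\pi\equiv\zeta\pi\pmod{\pi^2}$, where $\zeta$ is the root of unity whose argument is $1/e$ of a full turn. Let $\sigma$ act on $(\mfo')^n$ semilinearly, permuting the coordinates. Since $\mathcal R$ comes from $\widetilde{\mathcal X}$, the submodule $R'$ has a basis fixed by $\sigma$. Hence $\sigma$ acts trivially on $R'/\pi R'$.

Let $V_l$ be the image of $\pi^{-l}R'\cap(\mfo')^n$ in $(\mfo'/\pi)^n$. Then $\sigma$ acts on $V_l/V_{l-1}$ by $\zeta^{-l}$. So the permutation matrix of $\sigma$ has eigenvalues $1,\zeta^{-k_1},\dots,\zeta^{-k_{n-1}}$. If $\sigma$ has $c$ fixed points, it follows that $\sum_j\zeta^{k_j}=c-1$.

For real $u$ we have $1-\operatorname{Re}\zeta^u\leq6.3\,|u|/e$. Thus, for every real $y$,
\[
\frac{6.3}e\sum_j|k_j-y|\geq\sum_j\bigl(1-\operatorname{Re}\zeta^{k_j-y}\bigr)\geq n-1-|c-1|.
\]
If $c\geq1$, the right side is $n-c\geq v_i$. If $c=0$, it is $n-2\geq0.9\,(n-1)\geq0.9\,v_i$.
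\end{proof}

Call $D_i$ \emph{principal} if $v_i=0$ and its type is $(1,\dots,1)$.

\begin{lemma}\label{lem:numerical}
We have $P_i\leq(n/4+1)L_i/2$ for all $i$. If $n\geq10^6$, then
\[
\frac{aL_i}2-P_i\geq\begin{cases}1&\text{if $D_i$ is principal},\\2+nv_i/200&\text{otherwise}.\end{cases}
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:dim} to the family of Lemma \ref{lem:divisor}(1), for which $\delta=e_iL_i/2$. Part (1) of that theorem gives the first assertion, and part (3) gives
\[
aL_i/2-P_i\geq n\Delta_i/(25e_i).
\]
If $v_i\geq1$, the right side is at least $nv_i/175\geq2+nv_i/200$. If $v_i=0$ and $\Delta_i\neq0$, then $e_i=1$ and $\Delta_i\geq1$, so the right side is at least $2$.

In the remaining case $e_i=1$ and the type is $(k,\dots,k)$ with $k\geq1$. Then $aL_i/2=(Q+1)k$, while $P_i\leq Qk$ by Theorem \ref{thm:dim}(2). So $aL_i/2-P_i\geq k$.
\end{proof}

\subsection{The local zeta function}
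\begin{proposition}\label{prop:localzeta}
There is $p_0=p_0(n)$ with the following properties. Let $E$ be an \'etale $\Q_p$-algebra of degree $n$.
\begin{enumerate}
\item The series $Z_E(s)$ converges for real $s>n/4+2$. If $p>p_0$ and $E$ is unramified, then $Z_E(s)=1+O(p^{n/4+1-s})$ in this range.
\item Let $n\geq10^6$. There is $s_0=s_0(n)$ with $a-\frac1{4(n-1)}\leq s_0<a$ such that, for all $p$ and $E$,
\[
p^{v(E)(1-s_0)/2}Z_E(s_0)\ll p^{-nv(E)/200}.
\]
If $p>p_0$ and $E$ is unramified, then the lattices with $R_I\notin\{\Mfo_E,\ \Z_p+p\Mfo_E\}$ contribute $O(p^{-3/2})$ to $Z_E(s_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:measure},
\begin{equation}\label{eq:integral}
p^{v(E)(1-s)/2}Z_E(s)\asymp\int_{E_\xi\cong E}|\mathfrak d|^{s/2}\,|\omega|.
\end{equation}
The space $\widetilde{\mathcal X}(\Q_p)$ is compact. Near each of its points, the integrand is at most a constant times $\prod_i|u_i|^{sL_i/2-P_i-1}$, where the $u_i$ are local coordinates. So the integral converges for every $p$ as soon as $sL_i/2>P_i$ for all $i$.

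Choose $p_0>n$ so that all the data above have good reduction at the primes $p>p_0$. For such $p$, a point $\xi\in\mathcal X(\Q_p)$ extends to a $\Z_p$-point of $\widetilde{\mathcal X}$. Let $m=(m_i)$ be its intersection multiplicities with the $D_i$. We use three facts.
\begin{enumerate}
\item[(a)] $2\delta+v(E_\xi)=\sum m_iL_i$.
\item[(b)] The points with a given $m$ have volume $O(p^{\sum m_iP_i})$. Indeed, equations for the components through an $\F_p$-point are part of a system of coordinates on its residue disc. So these points have measure $O(p^{-\sum m_i})$ for the standard measure of the smooth model, while the density of $|\omega|$ is $p^{\sum m_i(P_i+1)}$.
\item[(c)] $v(E_\xi)\leq\sum m_iv_i$. By Abhyankar's lemma \cite[XIII, \S5]{SGA}, the inertia of $E_\xi$ is generated by $\prod\tau_i^{m_i}$, where each $\tau_i$ has the cycle type of $\sigma_i$. The ramification is tame, so $v(E_\xi)$ is $n$ minus the number of cycles of this product. That is the least number of transpositions needed to write it, and this number is subadditive.
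\end{enumerate}
By (a) and (b), a given $m$ contributes to the integral in \eqref{eq:integral} at most
\begin{equation}\label{eq:contribution}
O\bigl(p^{-\sum m_i(sL_i/2-P_i)}\bigr).
\end{equation}

For (1), convergence follows from Lemma \ref{lem:numerical}. If $E$ is unramified and $\delta\geq1$, then $\sum m_iL_i\geq2$. Summing \eqref{eq:contribution} over these $m$ gives $O(p^{n/4+1-s})$.

For (2), choose $s_0$ in the stated range with $(a-s_0)L_i\leq1/2$ for all $i$. By Lemma \ref{lem:numerical}, the number $s_0L_i/2-P_i$ is at least $3/4$ for principal $D_i$, and at least $7/4+nv_i/200$ otherwise. For $p>p_0$, the first estimate now follows from (c) and \eqref{eq:contribution}. For $p\leq p_0$ it follows from convergence, since there are only finitely many $E$.

The sum of \eqref{eq:contribution} at $s=s_0$ is $O(p^{-3/2})$ once we omit $m=0$ and the unit vectors at principal divisors. If $m=0$, then $R_\xi=\Mfo_E$. Suppose that $m$ is the unit vector at a principal $D_i$. Away from the other components, the cover $\mathcal Z$ extends to a finite \'etale cover across $D_i$. On it the primitive idempotents have at most simple poles, because the type is $(1,\dots,1)$. Hence $p\Mfo_E\subset R_\xi$. Since $\delta=n-1$ by (a), we get $R_\xi=\Z_p+p\Mfo_E$.
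\end{proof}

\begin{lemma}\label{lem:mainterm}
Let $E/\Q_p$ be unramified. The number of lattices with $\hat I=\Mfo_E$ and $R_I=\Z_p+p\Mfo_E$ is $b\,p^Q(1+O(1/p))$.
\end{lemma}

\begin{proof}
Such a lattice contains $p\Mfo_E$. So these lattices correspond to the subspaces of $\Mfo_E/p\Mfo_E$ that are stable under scalars only; such a subspace automatically generates the unit ideal.

Exactly $b$ of the Grassmannians of $\Mfo_E/p\Mfo_E$ have dimension $Q$, and the others have smaller dimension. Consider a non-zero proper subspace that is stable under a non-scalar element. Over $\overline\F_p$ it is stable under a non-trivial idempotent. Hence one of its Pl\"ucker coordinates vanishes, in the basis of primitive idempotents. This excludes only $O(p^{Q-1})$ subspaces.
\end{proof}

\subsection{The orbital integral of a single order}
\begin{proposition}\label{prop:single}
Let $R$ be an order of index $p^\delta$ in an \'etale $\Q_p$-algebra $E$ of degree $n$. The number of fractional $R$-ideals with $\hat I=\Mfo$ is $O\bigl((1+\delta)^np^{Q\delta/(n-1)}\bigr)$.
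\end{proposition}

\begin{proof}
Put $c=0$ if $p\geq2n$, and $c=\lceil\log_2(2n)\rceil$ otherwise. The projection of $I$ to each field factor of $E$ contains a unit. So at least half of the elements $u\in I$, in measure, satisfy $p^c\Mfo\subset u\Mfo$. Integrating over these $u\in\Mfo$ shows that the number of $I$ is at most
\[
2\max_u\sum_{Ru\subset I'\subset\Mfo}[\Mfo:I'],
\]
where $I'$ runs over all subgroups.

Let $r_1,r_2,\dots$ be the ranks of the successive quotients of the $p$-adic filtration of $\Mfo/Ru$. Let $c_1,c_2,\dots$ be those of $\Mfo/I'$. By Birkhoff's formula \cite{But}, the number of $I'$ with given $(c_l)$ is
\[
\prod_lp^{c_{l+1}(r_l-c_l)}\binom{r_l-c_{l+1}}{c_l-c_{l+1}}_p\leq4^np^{\sum c_l(r_l-c_l)}.
\]
Each of them has index $p^{\sum c_l}$. Moreover $c_l(r_l+1-c_l)\leq Q_{r_l+1}$, and there are $O((1+\delta)^n)$ possible sequences $(c_l)$.

Suppose that $c=0$. Then $\Mfo/Ru\cong\Mfo/R$, so $r_l\leq n-1$ and $\sum r_l=\delta$. The sequence $Q_{r+1}/r$ is non-decreasing, and therefore $\sum_lQ_{r_l+1}\leq Q\delta/(n-1)$.

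If $c>0$, then $p<2n$, and $\Mfo/Ru$ contains a copy of $\Mfo/R$ with bounded index. This changes $\sum_lQ_{r_l+1}$ by $O(1)$, and so changes the bound by a constant factor.
\end{proof}

\part{Global Theory}

\section*{Notations}
\begin{itemize}
\item $E$ is now a number field of degree $n\geq2$. Its class number is $h_E$, and $d_E=|\disc\Mfo_E|$. Thus $|\disc R|=d_E[\Mfo_E:R]^2$ for an order $R$.
\item A subscript $p$ denotes the tensor product with $\Z_p$.
\item $N_p(R)$ is the number of lattices $I\subset E_p$ with $\hat I=\Mfo_{E,p}$ and $R_I=R_p$.
\item For a Dirichlet series $H$, we write $\|H\|$ for the sum of the absolute values of its terms at the point $s_0$ of Proposition \ref{prop:localzeta}.
\end{itemize}

\section{Mean values: local--global argument}\label{sec:mean}

\begin{lemma}\label{lem:localglobal}
For every order $R$ of $E$,
\[
\#\cl(R)=\frac{h_E\prod_pN_p(R)}{[\Mfo_E^\times:R^\times]},\qquad
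M(R)=M(\Mfo_E)\prod_pN_p(R),
\]
and
\[
g(R)=\prod_p\frac{N_p(R)}{[\Mfo_{E,p}^\times:R_p^\times]}.
\]
\end{lemma}

\begin{proof}
Let $\mfa$ run over representatives of $\Cl(\Mfo_E)$. A lattice is the same as a collection of local lattices that are standard at almost all $p$. So there are $\prod_pN_p(R)$ lattices with $I\Mfo_E=\mfa$ and $(I:I)=R$. The group $\Mfo_E^\times$ acts on them with stabilizer $R^\times$. This proves the first formula.

The second follows from the first, since $\Reg(R)/w(R)=[\Mfo_E^\times:R^\times]\Reg(\Mfo_E)/w(\Mfo_E)$. For the third, $g(R)=\prod_p\#\cl(R_p)$ by \cite[Corollary 5.4(2)]{CHL}, and $\#\cl(R_p)$ is given by the same orbit count.
\end{proof}

An order is likewise determined by its completions. So Lemma \ref{lem:localglobal} gives
\begin{align}
\sum_{R\subset E}M(R)\,|\disc R|^{-s/2}&=\frac{M(\Mfo_E)}{\sqrt{d_E}}\cdot d_E^{(1-s)/2}\prod_pZ_{E_p}(s),\label{eq:eulerM}\\
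\sum_{R\subset E}g(R)\,|\disc R|^{(1-s)/2}&=d_E^{(1-s)/2}\prod_pZ'_{E_p}(s).\label{eq:eulerg}
\end{align}
Here $Z'_{E_p}$ is the series \eqref{eq:Z} with the term of $I$ multiplied by $[\Mfo_{E,p}:R_I]/[\Mfo_{E,p}^\times:R_I^\times]$. This factor is $1$ for the maximal order, and it always lies between $(1-1/p)^n$ and $(1-1/p)^{-n}$.

\begin{theorem}\label{thm:main}
Let $n\geq10^6$ and let $\mathcal F$ be as in Theorem \ref{intro:main}. There are $\eta=\eta(n)>0$ and polynomials $\Pi,\Pi'$ of degree $b-1$, with positive leading coefficients, such that
\begin{align*}
\sum_{|\disc R|\leq X}M(R)&=X^{a/2}\,\Pi(\log X)+O(X^{a/2-\eta}),\\
\sum_{|\disc R|\leq X}g(R)&=X^{(a-1)/2}\,\Pi'(\log X)+O(X^{(a-1)/2-\eta}).
\end{align*}
The leading coefficient of $\Pi$ is the convergent sum
\[
C_{\mathcal F}=\frac1{(Q+1)(2n-2)^{b-1}}\sum_{E\in\mathcal F}\frac{M(\Mfo_E)}{d_E^{a/2}}\prod_p\Bigl(1-\frac1p\Bigr)^bZ_{E_p}(a).
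\]
\end{theorem}

\begin{proof}
Put
\[
H_E(s)=d_E^{(1-s)/2}\prod_p\bigl(1-p^{Q-(n-1)s}\bigr)^bZ_{E_p}(s).
\]
We have $p^{Q-(n-1)s_0}\leq p^{-3/4}$. Let $p>p_0$ be unramified in $E$. By Lemma \ref{lem:mainterm} and Proposition \ref{prop:localzeta}(2), the factor at $p$ has norm $1+O(p^{-3/2})$. At the other primes we use the first estimate of Proposition \ref{prop:localzeta}(2). Its constant enters once for each prime that divides $d_E$ or is at most $p_0$. So
\[
\|H_E\|\ll d_E^{1-n/200}.
\]

Landau's bound for the residue of $\zeta_E$ gives $M(\Mfo_E)/\sqrt{d_E}\ll(\log d_E)^{n-1}$. By \cite[Theorem 1.1]{LT}, for $n\geq6$ there are $O(Y^{1.564(\log n)^2})$ fields of degree $n$ with $d_E\leq Y$. For $n\geq10^6$ we have $n/200>1.564(\log n)^2+2$. Hence the series
\[
H(s)=\sum_{E\in\mathcal F}\frac{M(\Mfo_E)}{\sqrt{d_E}}H_E(s)=\sum_{j\geq1}\gamma_j\,j^{-s/2}
\]
satisfies $\|H\|<\infty$. Each $H_E(a)$ is an absolutely convergent product of positive factors, so $H(a)>0$.

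By \eqref{eq:eulerM}, the generating series of the masses is $\zeta((n-1)s-Q)^bH(s)$. Let $\tau_1=1$ and let $\tau_2$ be the divisor function. Partial summation and Dirichlet's estimate for the divisor sum give
\[
\sum_{N^{2n-2}\leq Y}\tau_b(N)N^Q=Y^{a/2}\,\Pi_0(\log Y)+O(Y^{s_0/2})\qquad(Y>0).
\]
Here $\Pi_0$ has degree $b-1$ and leading coefficient $(Q+1)^{-1}(2n-2)^{1-b}$. Put $Y=X/j$, multiply by $\gamma_j$, and sum over $j$. This proves the first formula, with $\eta=(a-s_0)/2$.

The local estimates used above hold also for $Z'_{E_p}$. So the series \eqref{eq:eulerg}, summed over $\mathcal F$, has a factorization of the same kind. The second formula follows in the same way, with $N^{Q-n+1}$ in place of $N^Q$.
\end{proof}

\begin{proposition}\label{prop:alln}
For every $n\geq2$, every $E$ and all $T\geq1$,
\[
T^a\ll_E\sum_{[\Mfo_E:R]\leq T}M(R)\ll_{E,\varepsilon}T^{n/4+2+\varepsilon}.
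\]
\end{proposition}

\begin{proof}
The product \eqref{eq:eulerM} converges for $s>n/4+2$ by Proposition \ref{prop:localzeta}(1). This gives the upper bound.

For the lower bound, take $R=\Z+N\Mfo_E$, where $N\leq T^{1/(n-1)}$ is squarefree and has no prime factor below a large constant. By Lemmas \ref{lem:mainterm} and \ref{lem:localglobal}, $M(R)\gg N^Q\prod_{p\mid N}(1-c/p)$ for some $c=c(n)$. The product has a positive mean value on these $N$. So the sum is $\gg T^{(Q+1)/(n-1)}$.
\end{proof}

\section{Ideal classes without regulators}\label{sec:unweighted}
To remove the regulator we need orders whose unit group has small index. Fix a totally real abelian field with Galois group $(\Z/n\Z)^2$. Let $\mathcal E$ be the finite set of its subfields of degree $n$. Every element of $(\Z/n\Z)^2$ lies in a subgroup of order $n$. So every large prime splits completely in some member of $\mathcal E$.

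\begin{lemma}\label{lem:units}
Let $E\in\mathcal E$. Let $N$ be a product of distinct sufficiently large primes that split completely in $E$. Suppose that $p-1$ divides $\Lambda$ for every $p\mid N$. Then, as $N\to\infty$,
\[
\#\cl(\Z+N\Mfo_E)\geq N^{Q-o(1)}\Lambda^{-n}.
\]
\end{lemma}

\begin{proof}
The group $\Mfo_E^\times$ has $n$ generators, and their $\Lambda$-th powers are congruent to $1$ modulo $N$. So the unit index is at most $\Lambda^n$. By Lemma \ref{lem:mainterm}, the local count at each $p\mid N$ is at least $p^Q/2$. Now apply Lemma \ref{lem:localglobal}.
\end{proof}

\begin{theorem}\label{thm:max}
Let $n\geq2$. Every order $R$ of degree $n$ satisfies
\[
\#\clb(R)\ll_{n,\varepsilon}h_E\,[\Mfo_E:R]^{Q/(n-1)+\varepsilon}\ll_{n,\varepsilon}|\disc R|^{Q/(2n-2)+\varepsilon}.
\]
There is an infinite sequence of orders with $\#\clb(R)=|\disc R|^{Q/(2n-2)+o(1)}$.
\end{theorem}

\begin{proof}
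As in Lemma \ref{lem:localglobal}, $\#\clb(R)$ is at most $h_E$ times the product of the local counts of Proposition \ref{prop:single}. These counts are $1$ at the primes not dividing $[\Mfo_E:R]$. This gives the first bound. The second follows from $h_E\ll d_E^{1/2+\varepsilon}$ and $Q\geq n-1$.

By \cite[Proposition 10]{APR}, there are $c>0$ and infinitely many $\Lambda$ such that more than $\exp(c\log\Lambda/\log\log\Lambda)$ primes satisfy $p-1\mid\Lambda$. Discard the small ones. A fixed positive proportion of the rest split completely in one $E\in\mathcal E$. Let $N$ be their product. Then $\Lambda=N^{o(1)}$. The order $\Z+N\Mfo_E$ has discriminant $d_EN^{2n-2}$, so Lemma \ref{lem:units} gives the required sequence.
\end{proof}

For the last theorem we use the following result of \cite{OAI}: \emph{for every fixed $\varepsilon>0$, there are at least $y^{1-o(1)}$ primes $p\in(2y,5y]$ such that $p-1$ has no prime factor exceeding $y^\varepsilon$.} We multiply such primes together, as in Erd\H os's construction of numbers with many preimages under Euler's function.

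\begin{theorem}\label{thm:unweighted}
Let $n\geq10^6$, and let $R$ run over the orders in all number fields of degree $n$, or in all totally real ones. Then $\sum_{|\disc R|\leq X}\#\cl(R)=X^{a/2+o(1)}$.
\end{theorem}

\begin{proof}
We have $\Reg(R)/w(R)\geq\Reg(\Mfo_E)/w(\Mfo_E)$, and the latter is bounded below by a positive absolute constant \cite{Fri}. So the upper bound follows from Theorem \ref{thm:main}.

For the lower bound, fix $\varepsilon\in(0,1/2)$ and define $Y$ by $X=Y^{2n-2}\max_{E\in\mathcal E}d_E$. Put
\[
y=(\log Y)^{1/(2\varepsilon)},\qquad u=\lfloor\log Y/\log(5y)\rfloor.
\]
At least $y^{1-o(1)}$ of the primes supplied by \cite{OAI} split completely in one field $E\in\mathcal E$. Let $N$ run over the products of $u$ distinct such primes. Then $Y^{1-o(1)}\leq N\leq Y$. Since $u\leq y^{2\varepsilon}$, the number of these $N$ is at least
\[
\bigl(y^{1-o(1)}/u\bigr)^u\geq Y^{1-2\varepsilon-o(1)}.
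\]
The least common multiple of the numbers $p-1$ is at most $(5y)^{y^\varepsilon}=Y^{o(1)}$. By Lemma \ref{lem:units}, the orders $\Z+N\Mfo_E$ contribute at least $Y^{Q+1-2\varepsilon-o(1)}$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\end{document}
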